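\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd,hyperref}
\setenumerate[1]{label=(\roman*),leftmargin=*}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\HP}{\mathbf{HP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BSTop}{\mathrm{BSTop}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\hY}{\widehat{Y}}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
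\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{nconvention}{Convention}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}

\begin{document}

\title[Pontryagin--Weiss classes away from two]{Pontryagin--Weiss classes and surgery\\ on fibre bundles away from two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $d\ge6$ the stabilisation map $\G(d)/\Top(d)\to\G/\Top$ is surjective on homotopy groups once $2$ is inverted, and that its sixfold loop map has a section at every odd prime. The surjectivity was known rationally, and it fails at $2$. It follows that every homotopy sphere of odd order that bounds a parallelisable manifold comes from a family of diffeomorphisms of the $6$-disc. It also follows that, for $2$-connected manifolds, surgery theory constructs fibre bundles over spheres of arbitrarily high dimension, up to powers of $2$. The proof combines an Adams conjecture for the little discs operad with Washington's theorem on generalised Bernoulli numbers.
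\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Surgery theory is an effective way to construct block bundles of high-dimensional manifolds. Classical methods turn these into fibre bundles only when the dimension of the base is small compared with that of the fibre. Building on work of Weiss \cite{WeissP}, Krannich and Kupers \cite{KK} showed that for Euclidean spaces, and for many manifolds with boundary, this restriction disappears after rationalisation. We show that it suffices to invert the prime $2$. We first state the result for Euclidean spaces, then give two applications, and finally describe the method.

\subsection*{Euclidean bundles}
Write $\Top(d)$ for the group of homeomorphisms of $\R^d$ and $\G(d)$ for the monoid of homotopy equivalences of $S^{d-1}$. The space $\G(d)/\Top(d)$ classifies $\R^d$-bundles with a trivialisation of their spherical fibration. The homotopy groups of its stable version $\G/\Top$ are the surgery obstruction groups of $\Z$. After inverting $2$ they are concentrated in degrees $4k>0$, and the Hirzebruch class $\cL_k$ takes the value $\pm8$ on a generator of $\pi_{4k}(\G/\Top)\cong\Z$.

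A vector bundle of rank $d$ over $S^{4k}$ has $\cL_k=0$ if $2k>d$. Weiss \cite{WeissP} discovered that Euclidean bundles behave differently. Galatius and Randal-Williams \cite{GRWInd} proved that the Pontryagin classes of Euclidean bundles of fixed rank $d\ge6$ are algebraically independent. Krannich and Kupers \cite[Theorem A]{KK} proved that each of them is nonzero on such a bundle over a sphere. Thus some unspecified multiple of each element of $\pi_{4k}(\G/\Top)$ has a representative of rank $6$. Our main result is that no odd factor is needed.

\begin{bigthm}\label{thm:main}
For $d\ge6$, the stabilisation map $\G(d)/\Top(d)\to\G/\Top$ is surjective on homotopy groups after inverting $2$. Moreover, for every odd prime $p$, the map
\[\Omega_0^6(\G(d)/\Top(d))\longrightarrow\Omega_0^6(\G/\Top)\]
admits a section after $p$-completion.
\end{bigthm}

In particular, for every $k\ge1$ there is a fibre homotopically trivial $\R^6$-bundle over $S^{4k}$ on which $\cL_k$ evaluates to a power of $2$.

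\begin{nrem}\ 
\begin{enumerate}
\item It is necessary to invert $2$, as we explain after Corollary~\ref{cor:grom}. We do not determine the powers of $2$ that occur.
\item We do not construct a section before looping, and we say nothing about $d=4,5$.
\end{enumerate}
\end{nrem}

\subsection*{Application I: The Gromoll filtration}
A family of diffeomorphisms of $D^d$ determines a homotopy sphere, which gives a map $\pi_j(\BDiff_\partial(D^d))\to\Theta_{d+j}$. Its images for varying $d$ form the \emph{Gromoll filtration} of the group of homotopy spheres \cite{Gromoll}. Antonelli, Burghelea and Kahn \cite{ABK} found nontrivial elements of the subgroup $bP_{4k}\le\Theta_{4k-1}$ of boundaries of parallelisable manifolds about halfway down this filtration. Crowley, Schick and Steimle \cite{CS,CSS} showed that certain spheres with nontrivial $\alpha$-invariant come from $D^6$. Since $bP_{4k}$ is finite, the rational results above say nothing about it. Theorem~\ref{thm:main} does.

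\begin{bigcor}\label{cor:grom}
For $k\ge2$, every element of odd order in $bP_{4k}$ lies in the image of
\[\pi_{4k-7}(\BDiff_\partial(D^6))\longrightarrow\Theta_{4k-1}.\]
\end{bigcor}

In contrast, Weiss \cite{WeissG} proved that the generator of $bP_{4k}$ lies only a bounded number of steps down the filtration. Corollary~\ref{cor:grom} therefore fails for elements of even order, and its proof shows that Theorem~\ref{thm:main} fails integrally.

\subsection*{Application II: Surgery for fibre bundles}
For a compact manifold $M$, consider the map
\begin{equation}\label{eq:forget}
\Aut_\partial(M)/\Homeo_\partial(M)\longrightarrow\Aut_\partial(M)/\widetilde{\Homeo}_\partial(M)
\end{equation}
that views a fibre homotopically trivialised fibre bundle as a block bundle. Surgery theory computes the target. Burghelea and Lashof \cite{BL} showed that \eqref{eq:forget} is surjective on homotopy groups after inverting $2$, in a range of degrees bounded in terms of $\dim M$. We remove the upper bound for $2$-connected manifolds.

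\begin{bigthm}\label{thm:BL}
Let $M$ be a compact smoothable $2$-connected manifold of dimension $d\ge9$ whose boundary is empty or $2$-connected. Then \eqref{eq:forget} is surjective on $\pi_j(-)[\tfrac12]$ for all $j\ge6$.
\end{bigthm}

\begin{nrem}\ 
\begin{enumerate}
\item The closest earlier result is \cite[Theorem D]{KK}. It gives rational surjectivity for all $j\ge1$ when $d\ge13$ and the boundary is $2$-connected, hence nonempty. Theorem~\ref{thm:BL} is new for closed manifolds even rationally.
\item The degrees $1\le j\le5$ that we omit lie in the range of \cite{BL} once $d$ is large.
\end{enumerate}
\end{nrem}

\subsection*{An Adams conjecture for the $E_4$-operad}
A Euclidean bundle of rank $d$ determines a bundle of little $d$-discs operads. The mechanism behind \cite{KK} is that the vertical tangent bundle of a manifold bundle can be changed at will, as long as this bundle of operads stays the same. Rationally there are many such changes, because the bundle of operads becomes trivial after two stabilisations \cite[Theorem G]{KK}. This is false at a prime, since the operad remembers the $J$-homomorphism. We use the following result instead, in which $\hE_4$ denotes the $p$-profinite completion of $E_4$.

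\begin{bigthm}\label{thm:adams}
Let $p$ be an odd prime and $q$ a positive integer prime to $p$. The composition
\[\BSO(3)_{(p)}\longrightarrow\BSO(4)_{(p)}\longrightarrow\B\Aut(\hE_4)\]
is invariant up to homotopy under the unstable Adams operation $\psi^q$.
\end{bigthm}

The proof follows the idea of Sullivan's proof of the Adams conjecture \cite{Sullivan}. It uses the Galois action on little discs operads due to Horel and Boavida de Brito \cite{Horel,BH}; see \cite{BCH} for a related use of this action in rational homotopy theory.

We use Theorem~\ref{thm:adams} to change the tangent bundle of a family of $6$-manifolds. As in \cite{WeissP,KK}, the family signature theorem then forces an exotic Euclidean bundle to appear near the boundary. Its Hirzebruch class is a \emph{signature defect}, and the task is to make this defect a $p$-adic unit in all degrees at once. Stable maps out of $\CP^\infty$, of the kind used by Madsen and Tillmann \cite{MT,GMT}, produce defects involving a single Bernoulli number, and these fail to be units at irregular primes. A torus of rank two produces products of two Bernoulli numbers, and a theorem of Washington \cite{Washington} implies that one of these is always a unit. The resulting bundles assemble into a family over $\Sigma^6\BU$, which is fibre homotopically trivial by Miller's theorem \cite{Miller}.

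\section{Preliminaries}\label{sec:prelim}

\begin{nconvention}
We work with $\infty$-categories, so limits, colimits and quotients are homotopy invariant. We fix an odd prime $p$ and a positive integer $q$ prime to $p$. From Section~\ref{sec:pair} on, $q$ generates $(\Z/p^2)^\times$, and $q=2$ if $p=3$. We write $(-)_{(p)}$ for localisation and $(-)^\wedge$ for completion at $p$. A nilpotent space has \emph{finite type} if its homotopy groups are finitely generated. We do not distinguish between a bundle and its classifying map.
\end{nconvention}

\subsection{Localisation and completion}
We use the following facts. For the first two see \cite[Chapters 4, 11, 13]{MP}. The third is a consequence of Miller's theorem \cite{Miller} due to Friedlander and Mislin \cite{FM}, applied to the groups $\mathrm U(n)$.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If a pointed space is built from nilpotent spaces of finite type by finitely many pullbacks, then its basepoint component is nilpotent of finite type, and its formation commutes with $p$-completion. This applies to spaces of maps out of finite complexes.
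\item\label{F2} If $K$ is a finite complex and $Y$ is $1$-connected of finite type, then $[K,Y_{(p)}]\to[K,Y^\wedge]$ is injective.
\item\label{F3} Call a space $Z$ \emph{null} if $Z\to\Map(\BU,Z)$ is an equivalence. If $K$ is a $1$-connected finite complex, then $K^\wedge$ is null.
\end{enumerate}
Null spaces are closed under limits and under passing to unions of components. We also use that $\BSTop(d)$ has finite type for $d=6$ and $d\ge8$ \cite{Kupers}.

Put $H:=\BSO(3)_{(p)}\simeq\HP^\infty_{(p)}$, which is $3$-connected. The map $\BO(2)\to\BSO(3)$ has fibre $\mathbf{RP}^2$, so $\BO(2)\to H$ is a $\Z_{(p)}$-homology equivalence. The Adams operation $\psi=\psi^q\colon H\to H$ is induced by the endomorphism of $\mathrm O(2)=\mathrm{SO}(2)\rtimes C_2$ that raises rotations to the $q$th power. It acts on $\pi_4(H)$ by $q^2$. We write $\xi$ for the tautological $p$-local bundle of rank $3$ over $H$. It restricts to $L\oplus\R$ on $\CP^\infty=\BSO(2)$, where $L$ is the tautological complex line bundle.

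\begin{lem}\label{lem:weyl}
Let $Y$ be $1$-connected and $p$-local, and let $K$ be any space. Two maps $K\times H\to Y$ are homotopic if their restrictions to $K\times\CP^\infty$ are.
\end{lem}

\begin{proof}
We have $\Map(K\times H,Y)\simeq\Map(K\times\CP^\infty,Y)^{hC_2}$. So it suffices to show that $\mathcal C^{hC_2}$ is connected, if nonempty, for each invariant component $\mathcal C$ of the mapping space. As $Y$ is local with respect to the self-map of $S^1$ of degree $2$, so is $\mathcal C$. Squaring is therefore bijective on $\pi_i(\mathcal C)$ for $i\ge1$, and the positive-degree cohomology of $C_2$ with these coefficients vanishes. This includes the nonabelian case: if the involution $\tau$ inverts $a\in\pi_1(\mathcal C)$, then $a=b\,\tau(b)^{-1}$ for the square root $b$ of $a$. The claim follows by obstruction theory.
\end{proof}

\subsection{Operads}
We follow the conventions of \cite[Section 2.2]{KK}. Reduced operads are presheaves on a category $\Phi$ of forests that satisfy conditions involving only finite products. There are maps $t\colon\B\Top(d)\to\B\Aut(E_d)$ and equivalences $E_a\otimes E_b\simeq E_{a+b}$, under which products of homeomorphisms correspond to tensor products of automorphisms \cite[Lemma 2.2]{KK}. We write $Y^m_d$ for the universal cover of $\B\Aut_{\le m}(E_d)$, the classifying space of the automorphisms of the truncation to arity $\le m$. We write $t^m\colon\BSTop(d)\to Y_d^m$ for the map induced by $t$.

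The completion functor $K\mapsto\widehat K$ from spaces to $p$-profinite spaces is left adjoint to the limit functor $|-|$, and it preserves finite products of spaces with finite-dimensional $\F_p$-homology in each degree. Imposing the same product conditions on presheaves of $p$-profinite spaces defines \emph{reduced $p$-profinite operads}, such as $\hE_d$. For $d\ge3$ the operad $E_d^\wedge:=|\hE_d|$ is the aritywise $p$-completion of $E_d$. We write $\hY_d$ for the universal cover of $\B\Aut(\hE_d)$, and again $t\colon\BSTop(d)\to\hY_d$ for the induced map.

\begin{lem}\label{lem:operads}\ 
\begin{enumerate}
\item\label{op:i} For $d\ge2$ the space $\hY_d$ is $p$-complete. For $d\ge3$ the space $\Omega\hY_d$ is null.
\item\label{op:ii} For $d\ge3$ the space $Y_d^m$ has finite type, and there is a map $\hY_d\to(Y_d^m)^\wedge$ under $\BSTop(d)$.
\item\label{op:iii} For $a,b\ge2$ there is a map of $E_1$-groups $\otimes\colon\Aut(\hE_a)\times\Aut(\hE_b)\to\Aut(\hE_{a+b})$ that is compatible with $\Top(a)\times\Top(b)\to\Top(a+b)$.
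\end{enumerate}
\end{lem}

\begin{proof}
The space $\Map(\hE_d,\hE_d)\simeq\Map(E_d,|\hE_d|)$ is built by limits from the spaces $|\hE_d(j)|$. These are $\F_p$-local, and for $d\ge3$ they are null by \ref{F3}. This proves \ref{op:i}.

For \ref{op:ii} we use the results of G\"oppl and Weiss \cite{GW} recalled in \cite[Sections 2.2.5--2.2.6]{KK}. The space $\Map_{\le j}(E_d,\mathcal P)$ is obtained from $\Map_{\le j-1}(E_d,\mathcal P)$ by pullbacks involving spaces of $\Sigma_j$-maps. The sources of these maps are $E_d(j)$ and its latching object, which are finite free $\Sigma_j$-complexes. Their targets are $\mathcal P(j)$ and its matching object, which is a finite limit of spaces $\mathcal P(i)$. Hence $\Map_{\le m}(E_d,\mathcal P)$ is built from the $\mathcal P(j)$ by finitely many pullbacks, naturally in the reduced operad $\mathcal P$. By \ref{F1}, the identity component of $\Map_{\le m}(E_d,E_d)$ has finite type, and its completion is the identity component of $\Map_{\le m}(E_d,E_d^\wedge)\simeq\Map_{\le m}(E^\wedge_d,E_d^\wedge)$. So $(Y^m_d)^\wedge$ is the universal cover of $\B\Aut_{\le m}(E_d^\wedge)$, and the required map is given by applying $|-|$ and truncating.

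For \ref{op:iii} we adapt \cite[Appendix B.3]{KK}. By the result of Hinich and Moerdijk \cite{HM} recalled there, the tensor product of reduced operads $\mathcal O$ and $\mathcal P$ is the universal reduced operad under the presheaf
\[\mathcal O\boxtimes\mathcal P:=\int^{S,T\in\Phi}\mathcal O(S)\times\mathcal P(T)\times\mathrm{Hom}(-,S\otimes T).\]
The same coend makes sense for presheaves of $p$-profinite spaces, and completion takes $E_a\boxtimes E_b$ to $\hE_a\boxtimes\hE_b$. If $\mathcal Q$ is a reduced $p$-profinite operad, then $|\mathcal Q|$ is a reduced operad, so
\[\Map(\hE_a\boxtimes\hE_b,\mathcal Q)\simeq\Map(E_a\boxtimes E_b,|\mathcal Q|)\simeq\Map(E_{a+b},|\mathcal Q|)\simeq\Map(\hE_{a+b},\mathcal Q).\]
These equivalences are natural in $\mathcal Q$ and $\Top(a)\times\Top(b)$-equivariant. The group $\Aut(\hE_a)\times\Aut(\hE_b)$ acts on the left-hand side, and hence on $\hE_{a+b}$ by the Yoneda lemma.
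\end{proof}

\subsection{Changing the tangent bundle of a fibre bundle}
Call a compact manifold $M$ of dimension $d\ge5$ \emph{admissible} if it is smoothable and $2$-connected, and its boundary is empty or $2$-connected. We associate to it a manifold $M_0$ and a decomposition $\partial M_0=A\cup D$.
\begin{itemize}[leftmargin=*]
\item If $\partial M\ne\varnothing$, then $M_0=M$, $D\subset\partial M$ is a $(d-1)$-disc, and $A=\partial M\setminus\mathrm{int}(D)$.
\item If $M$ is closed, then $M_0$ is the complement of an open disc, $D=\partial M_0$, and $A=\varnothing$.
\end{itemize}
Let $\Emb_A(M_0)^\times$ be the group of topological self-embeddings of $M_0$ that fix $A$ and are invertible up to isotopy. Let $\Aut_A(M_0,D)$ be the group of homotopy automorphisms that fix $A$ and preserve $D$.

The following statement is the part of the proof of \cite[Theorem 5.1]{KK} that comes before rationalisation; see Section 5.2.1 and the proof of Lemma 5.4 there. It rests on \cite{KKop}, and goes back to \cite{BW}.

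\begin{thm}[Krannich--Kupers]\label{thm:KK}
Given an admissible $M$ and $r\ge0$, there are an integer $m$ and a pullback square of connected pointed spaces
\[\begin{tikzcd}[row sep=0.4cm]P\rar\dar&P'\dar\\ \mathcal T\rar&\mathcal T'\end{tikzcd}\]
with the following properties.
\begin{enumerate}
\item $\mathcal T$ is the component of the tangent bundle in $\Map_A(M_0,\B\Top(d))/\Aut_A(M_0,D)$.
\item $\mathcal T'$ is a covering space of the corresponding component with $\B\Aut_{\le m}(E_d)$ in place of $\B\Top(d)$, and the bottom map is induced by $t$.
\item The derivative $\B\Emb_A(M_0)^\times\to\mathcal T$ factors through an $r$-connected map to $P$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:change}
For $M$, $r$ and $m$ as in Theorem~\ref{thm:KK}, the following hold.
\begin{enumerate}
\item\label{ch:i} Assume $\partial M\neq\varnothing$. Let $E\to S$ be an $M$-bundle with trivialised boundary over a connected pointed complex of dimension $\le r$, with fibre $M$ over the basepoint and vertical tangent bundle $T_vE$. Let $\tau\colon E\to\BSTop(d)$ agree with $T_vE$ on $(S\times A)\cup M$, and assume $t^m\tau\simeq t^mT_vE$ relative to this subspace. Then there are another such bundle $E'$, a fibre homotopy equivalence $h\colon E'\to E$ relative to $(S\times\partial M)\cup M$, and an isomorphism $T_vE'\cong h^*\tau$ relative to $(S\times A)\cup M$.
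\item\label{ch:ii} Let $2\le j\le r$. Every element of the kernel of
\[\pi_j(\Map_A(M_0,\BSTop(d)),TM_0)\longrightarrow\pi_j(\Map_A(M_0,Y^m_d),t^mTM_0)\]
is the restriction to $S^j\times M_0$ of the vertical tangent bundle of an element of $\pi_j(\Aut_\partial(M)/\Homeo_\partial(M))$.
\end{enumerate}
\end{cor}

\begin{proof}
Assume first that $\partial M\ne\varnothing$. Then $\Homeo_\partial(M)\simeq\Emb_A(M)^\times$ and $\Aut_\partial(M)\simeq\Aut_A(M,D)$ \cite[proof of Theorem F]{KK}. The bundle $E$ gives a pointed map $S\to P$, and $\tau$ gives a second pointed map $S\to\mathcal T$. The assumed homotopy lifts to a homotopy between the two composites to the covering space $\mathcal T'$. The pullback property gives a new map $S\to P$, which lifts to $\B\Homeo_\partial(M)$ as $\dim S\le r$. This proves \ref{ch:i}, and \ref{ch:ii} is the case of the trivial bundle over $S^j$.

If $M$ is closed, the same argument gives an element of $\pi_j(\B\Emb(M_0)^\times)$ with the prescribed tangent bundle and a trivialisation of the associated fibration with fibre the pair $(M_0,D)$. Identify the interior of $M_0$ with $U=M\setminus\{*\}$. By isotopy extension and the Alexander trick, $\Homeo(M,*)\to\Emb(U)^\times$ is an equivalence on identity components. We thus obtain an $M$-bundle, and it remains to see that its underlying fibration is obtained by coning off $D$. The action on $D$ is defined in \cite[Section 4.1]{KK} by the equivalence
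\[D\simeq\mathrm{fib}_{\mathrm{id}}\big(\Emb(U\sqcup\R^d,U)\to\Emb(U,U)\big)_{\Emb(\R^d)}.\]
Replacing the target $U$ by $M$ gives a $\Homeo(M,*)$-space $C$ with an equivariant map of pairs $(U,D)\to(M,C)$. By isotopy extension this map is equivalent to $(M_0,S^{d-1})\subset(M,D^d)$. Hence $C$ is contractible, and $M$ is equivariantly the mapping cone of $D\to U$.
\end{proof}

\section{An Adams conjecture for little discs}

\subsection{The proof of Theorem~\ref{thm:adams}}
The space $\hE_2(j)$ is the classifying space of the pro-$p$ completion of the pure braid group. Every unit of $\Z_p$ is the effect on $\pi_1(\hE_2(2))\cong\Z_p$ of an automorphism of $\hE_2$, by surjectivity of the cyclotomic character; see \cite{Horel} and \cite[Theorem 7.1]{BH}. Choose an automorphism $\sigma$ that acts by $q$. Conjugation with $\sigma$ is a self-map $c_\sigma$ of $\hY_2$.

\begin{lem}\label{lem:conj}
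We have $c_\sigma\circ t(L)\simeq t(L^{\otimes q})$ as maps $\CP^\infty\to\hY_2$.
\end{lem}

\begin{proof}
The spaces $|\hE_2(j)|$ are aspherical, so $\hY_2$ is a $K(\pi,2)$. Here $\pi$ is the group of natural automorphisms of the canonical map $E_2\to|\hE_2|$ of operads in groupoids. Such an automorphism is determined by its value on one operation of each arity. Taking these operations to be composites of a binary one shows that evaluation in arity $2$ is an injection $\pi\to\Z_p$. It intertwines conjugation by $\sigma$ with multiplication by $q$. So the two maps agree on $\pi_2$, and are therefore homotopic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adams}]
Let $c\colon\hY_4\to\hY_4$ be conjugation with $\sigma\otimes\mathrm{id}$. By Lemmas~\ref{lem:operads}~\ref{op:iii} and~\ref{lem:conj} we have $c\circ t(V\oplus V')\simeq t(V^{\otimes q}\oplus V')$ for all complex line bundles $V$ and $V'$. Since $L\oplus\C\cong\C\oplus L$ as oriented bundles, we obtain
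\[t(L^{\otimes q}\oplus\C)\simeq c\circ t(L\oplus\C)\simeq c\circ t(\C\oplus L)\simeq t(\C\oplus L)\simeq t(L\oplus\C).\]
The outer terms are the restrictions to $\CP^\infty$ of $t(\psi^*\xi\oplus\R)$ and $t(\xi\oplus\R)$. These two maps $H\to\hY_4$ are therefore homotopic by Lemma~\ref{lem:weyl}.
\end{proof}

\subsection{Two tangential structures}\label{sec:pair}
We define a $3$-connected $p$-local space $X_1$ with two $p$-local bundles $\alpha_0$ and $\alpha_1$ of rank $3$.
\begin{itemize}[leftmargin=*]
\item If $p\ge5$, let $X_1=H$, $\alpha_0=\xi$ and $\alpha_1=\psi^*\xi$.
\item If $p=3$, let $X_1=S^4_{(3)}$, let $\alpha_0$ be trivial, and let $\alpha_1$ be $q^2-1=3$ times a generator of $\pi_4(H)$.
\end{itemize}
In both cases Theorem~\ref{thm:adams} gives $t(\alpha_0\oplus\R)\simeq t(\alpha_1\oplus\R)$ in $\hY_4$. For $p=3$ this is because $\pi_4(H)\to\pi_4(\hY_4)$ is invariant under multiplication by $q^2$. We set
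\[X:=X_1\times H\quad\text{and}\quad\theta_i:=\alpha_i\times\xi\colon X\longrightarrow\BSO(6)_{(p)}\quad\text{for }i=0,1.\]

\begin{prop}\label{prop:integral}
For all $m$ and $r$ there are a $3$-connected pointed space $X'$, a map $X'\to X$ that is $r$-connected after $p$-localisation, and pointed lifts $\theta_0',\theta_1'\colon X'\to\BSO(6)$ of $\theta_0,\theta_1$, such that $t^m\theta_0'$ and $t^m\theta_1'$ are homotopic as pointed maps to $Y_6^m$.
\end{prop}

\begin{proof}
On $X_1\times\CP^\infty$ the bundle $\theta_i$ is the product of $\alpha_i\oplus\R$ with $L$. So $t\theta_0\simeq t\theta_1$ on this space by Lemma~\ref{lem:operads}~\ref{op:iii}, and then on $X$ by Lemma~\ref{lem:weyl}. Choose a $3$-connected finite complex $K$ with a $p$-locally $r$-connected map to $X$, and abbreviate $Y=Y^m_6$. By Lemma~\ref{lem:operads}~\ref{op:ii} and \ref{F2}, the two maps $K\to Y_{(p)}$ are homotopic. A homotopy gives a map from $K$ to the target of
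\[\BSO(6)\times_{Y}\BSO(6)\longrightarrow\BSO(6)_{(p)}\times_{Y_{(p)}}\BSO(6)_{(p)}.\]
Source and target of the latter map are connected, and the higher homotopy groups of its fibre are torsion of order prime to $p$. Let $X'$ be the $3$-connected cover of its pullback to $K$. Then $X'\to K$ is a $p$-local equivalence, and the map $X'\to\BSO(6)\times_Y\BSO(6)$ provides the lifts and the homotopy.
\end{proof}

\section{Signature defects}\label{sec:defect}
Let $\MT\theta_0$ be the $p$-local Thom spectrum of $-\theta_0$, and $u$ its Thom class. The \emph{defect} of $z\in\pi_{4k-6}(\MT\theta_0)$ is
\[\Delta(z):=\big\langle u\cdot(\cL_k(\theta_0)-\cL_k(\theta_1)),z\big\rangle\in\Q.\]
Write $b_k$ for a generator of $\pi_{4k-6}(\BU)\cong\Z$. The goal of this section is the following result.

\begin{prop}\label{prop:units}
There is a map $\beta\colon\BU\to\Omega^\infty_0\MT\theta_0$ with $\Delta(\beta_*b_k)\in\Z_{(p)}^\times$ for all $k\ge2$.
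\end{prop}

\subsection{A lemma on Bernoulli numbers}
The next lemma says that the period polynomial of an Eisenstein series is nonzero modulo $p$. It is closely related to Harder's theorem on the denominators of Eisenstein classes. We deduce it from the following theorem of Washington \cite{Washington} (see also \cite{Sinnott}). \emph{Let $\ell\ne p$ be an odd prime and $\lambda$ an odd Dirichlet character. Then $B_{1,\lambda\chi}$ is a unit in $\overline\Z_p$ for all but finitely many characters $\chi$ of $\ell$-power order and conductor.}

\begin{lem}\label{lem:bernoulli}
Let $w$ be even with $4\le w\le p-1$. Then there are positive even integers $i$ and $j$ with $i+j=w$ such that $B_iB_j$ is a $p$-adic unit.
\end{lem}

\begin{proof}
All these products are $p$-integral. Assume that they are all divisible by $p$. Euler's identity
\[\sum_{0<i<w,\ i\text{ even}}\binom wiB_iB_{w-i}=-(w+1)B_w\]
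shows that $(w+1)B_w\equiv0\bmod p$. As $pB_{p-1}$ is a unit, it follows that $w\le p-3$ and $B_w\equiv0$.

Put $n=w-1$. For coprime integers $h$ and $c>0$, consider the generalised Dedekind sum
\[s(h,c):=\sum_{a=1}^{c-1}\frac ac\,B_n\Big(\Big\{\frac{ha}c\Big\}\Big).\]
It is $p$-integral if $p\nmid c$, it depends only on $h\bmod c$, and it is odd in $h$. For $h>0$, Apostol's reciprocity law \cite{Apostol} states that
\[w\big(hc^ns(h,c)+ch^ns(c,h)\big)=nB_w+\sum_{0\le i\le w,\ i\text{ even}}\binom wiB_iB_{w-i}h^ic^{w-i}.\]
By our assumption the right-hand side is divisible by $p$. We claim that $s(h,c)\equiv0$ whenever $p\nmid c$, and argue by induction on $c$. The case $c=1$ is clear. For $c>1$ we may assume $0<h<c$. Replacing $h$ by $c-h$ if necessary, we may also assume $p\nmid h$. Then $s(c,h)\equiv0$ by induction, so $s(h,c)\equiv0$ by reciprocity.

Now let $\chi$ be an odd primitive character whose conductor $c$ is a power of $3$. By primitivity, the sum $\sum_{h\bmod c}\chi(h)B_n(\{ha/c\})$ equals $\bar\chi(a)c^{1-n}B_{n,\chi}$ for every $a$. Therefore
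\[\sum_{h\in(\Z/c)^\times}\chi(h)s(h,c)=c^{1-n}B_{1,\bar\chi}B_{n,\chi},\]
so $B_{1,\bar\chi}B_{n,\chi}$ is not a unit in $\overline\Z_p$. The Kummer congruences give $B_{n,\chi}/n\equiv B_{1,\chi\omega^{n-1}}$, where $\omega$ is the Teichm\"uller character \cite[Theorem 5.11, Corollary 5.13]{WashingtonBook}. Each such $\chi$ is the product of the quadratic character of conductor $3$ with a character of $3$-power order. So by Washington's theorem, both $B_{1,\bar\chi}$ and $B_{1,\chi\omega^{n-1}}$ are units for all but finitely many $\chi$. This is a contradiction.
\end{proof}

\subsection{Moments}
The $n$th \emph{moment} of a power series $h\in\Q[[x]]$ is $h^{(n)}(0)$. If $h$ lies in the subring $\mathcal R:=\Z_{(p)}[[e^{2x}-1]]$, then its moments are $p$-integral, and
\begin{equation}\label{eq:periodic}
h^{(n)}(0)\equiv h^{(n+p-1)}(0)\bmod p\quad\text{for }n\ge1.
\end{equation}
Indeed, a given moment depends on only finitely many powers of $e^{2x}-1$, so it suffices to check this for the series $e^{2cx}$, where it is Fermat's little theorem. The ring $\mathcal R$ is closed under the substitutions $x\mapsto ax$ for positive integers $a$. Define
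\[g(x):=\coth(x)-q\coth(qx)\quad\text{and}\quad\tilde g(x):=g(x)-q\,g(qx).\]
Both lie in $\mathcal R$, since the poles at $x=0$ cancel and $(e^{2qx}-1)/(e^{2x}-1)$ is a unit of $\mathcal R$. Both are odd, and for odd $i$ their coefficients of $x^i$ are
\[g_i=2^{i+1}(1-q^{i+1})\frac{B_{i+1}}{(i+1)!}\quad\text{and}\quad\tilde g_i=(1-q^{i+1})g_i.\]

\begin{lem}\label{lem:moments}\ 
\begin{enumerate}
\item\label{mo:i} If $p=3$, then all odd moments of $g$ are units.
\item\label{mo:ii} If $p\ge5$, then some integral linear combination of series $\tilde g(ax)g(bx)$, with $a$ and $b$ positive integers, has all its positive even moments units.
\end{enumerate}
\end{lem}

\begin{proof}
For $p=3$ we have $g_1=-1$, so \ref{mo:i} follows from \eqref{eq:periodic}.

Let $p\ge5$, and fix an even $n$ with $2\le n\le p-1$. We claim that $\tilde g_ig_j$ is a unit for some odd $i,j$ with $i+j=n$. If $n\le p-3$, this follows from Lemma~\ref{lem:bernoulli} with $w=n+2$, since $q$ is a primitive root. If $n=p-1$, take $i=1$ and $j=p-2$. Then $\tilde g_1=(1-q^2)^2/3$ is a unit. So is $g_{p-2}$, because $1-q^{p-1}$ has valuation $1$ and $B_{p-1}$ has valuation $-1$.

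The coefficient of $x^n$ in $\tilde g(ax)g(x)$ is $\sum_i\tilde g_ig_{n-i}a^i$. As a polynomial in $a$ it is nonzero modulo $p$ and has degree at most $p-2$. It is therefore a unit for some $a=a_n$ with $1\le a_n\le p-1$. Put $h_n(x)=\tilde g(a_nx)g(x)$. By \eqref{eq:periodic}, the $N$th moment of $h_n$ is a unit for all positive $N\equiv n\bmod(p-1)$. Now consider
\[\sum_{2\le n\le p-1,\ n\text{ even}}\ \sum_{c=1}^{p-1}c^{\,p-1-n}\,h_n(cx).\]
Substituting $cx$ for $x$ multiplies the $N$th moment by $c^N$. So for positive even $N$, the $N$th moment of this sum is congruent to $-h_n^{(N)}(0)$, where $n\equiv N\bmod(p-1)$. This proves \ref{mo:ii}.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:units}}
We first recall a construction from \cite{MT,GMT}. Let $T$ be the $p$-local Thom spectrum of $\C-L$ over $\CP^\infty$. We write $x$ for the Euler class of $L$, and omit Thom classes and suspensions from the notation. Collapsing the bottom cell gives a map $T\to\Sigma^2\CP^\infty_+$ which multiplies by $x$ in cohomology.

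The fibrewise $q$th power is a $p$-local equivalence between the spherical fibrations of $L$ and $L^{\otimes q}$. So the self-map of $\CP^\infty$ classifying $L^{\otimes q}$ induces a self-map $\Psi$ of $T$. We multiply it by a unit so that it is the identity on the bottom cell. It then acts on cohomology by $F(x)\mapsto F(qx)$. The difference $1-\Psi$ vanishes on the bottom cell, so it factors through a map
\[\mu\colon\Sigma^2\CP^\infty_+\longrightarrow T\quad\text{with}\quad\mu^*F(x)=\frac{F(x)-F(qx)}x.\]
The total Hirzebruch class of $L$ is $f(x)=x\coth(x)$, and we have
\[\mu^*f(x)=g(x)\quad\text{and}\quad\mu^*\big(f(x)-f(qx)\big)=\tilde g(x).\]

The spectrum $\Sigma^6\MT\theta_0$ is the smash product of the Thom spectra of $\R^3-\alpha_0$ and $\R^3-\xi$. The second factor receives a map from $T$. We now construct a stable map
\[\gamma\colon\Sigma^e\CP^\infty\longrightarrow\Sigma^6\MT\theta_0\quad\text{with }e\in\{4,6\}\]
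that pulls back $\cL(\theta_0)-\cL(\theta_1)$ to a series whose $n$th moment is a unit for all $n\ge1$ with $4\mid 2n+e$.

If $p\ge5$, then $T\wedge T$ maps to $\Sigma^6\MT\theta_0$, and $\cL(\theta_0)-\cL(\theta_1)$ pulls back to $(f(x)-f(qx))f(y)$. Precompose with $\mu\wedge\mu$ and with the map $\CP^\infty\to\CP^\infty\times\CP^\infty$ classifying $(L^{\otimes a},L^{\otimes b})$. This gives a stable map out of $\Sigma^4\CP^\infty$ with associated series $\tilde g(ax)g(bx)$. We take $e=4$, and let $\gamma$ be the linear combination from Lemma~\ref{lem:moments}~\ref{mo:ii}.

If $p=3$, then $\alpha_0$ is trivial, so $S^4\wedge T$ maps to $\Sigma^6\MT\theta_0$. The class $\cL(\theta_0)-\cL(\theta_1)$ pulls back to $-\cL_1(\alpha_1)f(x)$. Here $\cL_1(\alpha_1)=p_1(\alpha_1)/3$ is a unit, because $p_1$ takes the value $\pm4$ on a generator of $\pi_4(\BSO(3))$. We take $e=6$ and $\gamma=S^4\wedge\mu$, and apply Lemma~\ref{lem:moments}~\ref{mo:i}.

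By a theorem of Segal \cite{Segal}, the infinite loop map $\Omega^\infty\Sigma^\infty\CP^\infty\to\BU$ that extends $L-1$ has a section. Under this section a generator of $\pi_{2n}(\BU)$ goes to a stable class on which $x^n/n!$ evaluates to $\pm1$. A power series therefore evaluates on this class to its $n$th moment, up to sign. We define $\beta$ as the composition
\[\BU\simeq\Omega_0^{6-e}\BU\longrightarrow\Omega_0^{6-e}\Omega^\infty\Sigma^\infty\CP^\infty\overset{\gamma}{\longrightarrow}\Omega_0^\infty\MT\theta_0.\]
Then $\Delta(\beta_*b_k)$ is up to sign the $n$th moment for $n=(4k-e)/2\ge1$, which is a unit.\qed

\section{Constructing Euclidean bundles}
Put $Z:=\Omega_0^6\BSTop(6)$. An element $z\in\pi_{4k-6}(Z)$ is an oriented $\R^6$-bundle over $S^{4k}$, and we write $\cL_k(z)\in\Q$ for its Hirzebruch number. This extends linearly to the homotopy groups of $Z_{(p)}$ and $Z^\wedge$.

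\subsection{Realising defects}
For even $r$, let $B_r\subset\BU$ be the $r$-skeleton of a cell structure with only even cells. Then $\pi_i(B_r)\cong\pi_i(\BU)$ for $i\le r$.

\begin{prop}\label{prop:realise}
For every even $r$ there is a pointed map $B_r\to Z_{(p)}$ that sends $b_k$ to an element on which $\cL_k$ is a unit, for all $k\ge2$ with $4k-6\le r$.
\end{prop}

\begin{proof}
Let $W=\sharp^g(S^3\times S^3)\setminus\mathrm{int}(D^6)$, with a fixed framing. For a tangential structure $\theta\colon B\to\BSO(6)$ with $B$ pointed and $3$-connected, the framing gives a $\theta$-structure on $W$ whose underlying map to $B$ is constant. Let $\mathcal M$ be its component in the moduli space of smooth $W$-bundles with $\theta$-structure, fixed on the boundary. Galatius and Randal-Williams \cite[Corollary 1.8]{GRW} proved that the Pontryagin--Thom map $\mathcal M\to\Omega_0^\infty\MT\theta$ is an integral homology isomorphism in a range of degrees that tends to infinity with $g$, independently of $\theta$.

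Choose $g$ so that this range includes all degrees $\le r+2$. Then choose $m$ as in Theorem~\ref{thm:KK} for $W$ and $r+2$. Finally choose $X'$, $\theta_0'$ and $\theta_1'$ as in Proposition~\ref{prop:integral} for $m$ and $r+7$. Take $\theta=\theta_0'$, and let $S$ be the $(r+2)$-skeleton of a cell structure on $\mathcal M$.

\emph{Step 1: changing the tangent bundle.} Over $S$ we have a $W$-bundle $E$ and a map $\ell\colon E\to X'$ with $T_vE=\theta_0'\ell$. The map $\ell$ is constant on $\partial E=S\times\partial W$ and on the fibre over the basepoint. The pointed homotopy $t^m\theta'_0\simeq t^m\theta'_1$ allows us to apply Corollary~\ref{cor:change}~\ref{ch:i} to $\tau=\theta_1'\ell$. We obtain a topological $W$-bundle $E'$ with trivialised boundary, a fibre homotopy equivalence $h\colon E'\to E$ relative to the boundary, and an isomorphism $T_vE'\cong h^*\tau$.

The bundle $T_vE'$ now has two trivialisations over $S\times\partial W$. One comes from the trivialisation of the boundary and the framing of $W$. The other comes from the isomorphism with $h^*\tau$, since $\ell$ is constant on the boundary. They agree over $S\times A$ and over the basepoint. Their difference is thus a pointed map
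\[\delta\colon S\longrightarrow\Omega^5_0\mathrm{STop}(6)\simeq Z.\]

\emph{Step 2: the Hirzebruch classes.} Let $k\ge2$, and let $\lambda_k\in\mathrm H^{4k-6}(Z;\Q)$ be the sixfold looping of $\cL_k$. Each of the two trivialisations extends $T_vE'$ to a bundle over $E'/\partial E'$. The first extension is obtained from the second by pinching off a copy of $S_+\wedge S^6$ along a collar of $S\times D$ and placing the bundle adjoint to $\delta$ on it. Integrating $\cL_k$ along the fibres gives
\[\int_{E'}\cL_k(T_vE')=\int_{E}\ell^*\cL_k(\theta_1')\pm\delta^*\lambda_k\quad\text{in }\mathrm H^{4k-6}(S;\Q),\]
with a universal sign. The left-hand side has positive degree, so it agrees with the corresponding class of the bundle of closed manifolds $E'\cup(S\times D^6)$. By the family signature theorem for topological bundles \cite{RW}, this class depends only on the local system of middle cohomology groups with its intersection form. It therefore equals the same class for $E$, which is $\int_E\ell^*\cL_k(\theta_0')$. We conclude that
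\begin{equation}\label{eq:defect}
\delta^*\lambda_k=\pm\int_E\ell^*\big(\cL_k(\theta_0')-\cL_k(\theta_1')\big).
\end{equation}

\emph{Step 3: passing to the infinite loop space.} The relative homology of the map $S\to\Omega_0^\infty\MT\theta_0'$ vanishes in degrees $\le r+2$, and the Postnikov truncation $\tau_{\le r}Z$ is an $H$-space. By obstruction theory, $\delta$ extends to a map
\[\bar\delta\colon\Omega_0^\infty\MT\theta_0'\longrightarrow\tau_{\le r}Z.\]
The right-hand side of \eqref{eq:defect} is, up to sign, pulled back from the class on $\Omega_0^\infty\MT\theta_0'$ induced by $u\cdot(\cL_k(\theta_0')-\cL_k(\theta_1'))$. Restriction to $S$ is injective on cohomology in degrees $\le r$. Hence $\cL_k(\bar\delta_*z)=\pm\Delta(z)$ for all $z\in\pi_{4k-6}(\MT\theta'_0)$ with $4k-6\le r$.

The map $\MT\theta_0'\to\MT\theta_0$ is $(r+1)$-connected after $p$-localisation. So the restriction to $B_r$ of the map $\beta$ from Proposition~\ref{prop:units} lifts to $(\Omega_0^\infty\MT\theta_0')_{(p)}$. Composing with $\bar\delta$ gives a map $B_r\to\tau_{\le r}Z_{(p)}$. It lifts to $Z_{(p)}$ because $\dim B_r\le r$, and the lift has the required property.
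\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}
We prove a more precise statement, which we will also use for Theorem~\ref{thm:BL}.

\begin{thm}\label{thm:section}
The map $\Omega_0^6(\G(6)/\Top(6))^\wedge\to\Omega_0^6(\G/\Top)^\wedge$ has a pointed section such that the induced map $s\colon\Omega_0^6(\G/\Top)^\wedge\to Z^\wedge$ becomes nullhomotopic in $\Omega^6\hY_6$.
\end{thm}

\begin{proof}
As $Z$ has finite type, the sets $[B_r,Z^\wedge]$ are profinite, and restriction and evaluation on homotopy groups are continuous. The classes that send $b_k$ to an element on which $\cL_k$ is a unit, for all $k\geq 2$ with $4k-6\le r$, form a closed subset. This subset is nonempty by Proposition~\ref{prop:realise}. By compactness the inverse limit of these subsets is nonempty. We thus obtain a map $\BU\to Z^\wedge$ that sends every $b_k$ to an element on which $\cL_k$ is a unit.

The space $\Omega^6\mathrm{BSG}(6)^\wedge$ is an iterated loop space of $\Map(S^5,(S^5)^\wedge)$, so it is null by \ref{F3}. The space $\Omega^6\hY_6$ is null by Lemma~\ref{lem:operads}~\ref{op:i}. Our map therefore becomes nullhomotopic in both. In particular it lifts to $\Omega_0^6(\G(6)/\Top(6))^\wedge$.

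Sullivan's equivalence $\G/\Top[\frac12]\simeq\BO[\frac12]$ (see \cite{MM}) and complexification give a map $\Omega_0^6(\G/\Top)^\wedge\to\BU^\wedge$. Its source has homotopy groups $\Z_p$ in the degrees $4k-6$ with $k\ge2$ and no others, and it is an isomorphism in these degrees. Consider the composition
\[\Omega_0^6(\G/\Top)^\wedge\longrightarrow\BU^\wedge\longrightarrow\Omega_0^6(\G(6)/\Top(6))^\wedge\longrightarrow\Omega_0^6(\G/\Top)^\wedge.\]
It sends a generator of $\pi_{4k-6}$ to an element on which $\cL_k$ is a unit. Such an element is a generator, since $\cL_k$ takes the value $\pm8$ on a generator of $\pi_{4k}(\G/\Top)$. So the composition is an equivalence. Precomposing the first two maps with its inverse gives the section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By stabilising we may assume $d=6$, where Theorem~\ref{thm:section} gives the section. The homotopy groups involved are finitely generated and $p$ was an arbitrary odd prime. So the map is surjective on $\pi_j(-)[\frac12]$ for $j\ge7$. The only other degree in which $\pi_j(\G/\Top)[\frac12]$ is nonzero is $j=4$. There $\pi_4(\G(6)/\mathrm O(6))\to\pi_4(\G/\mathrm O)$ is surjective, because $\G(6)\to\G$ and $\mathrm O(6)\to\mathrm O$ are $5$-connected. Moreover $\pi_4(\G/\mathrm O)\to\pi_4(\G/\Top)$ has cokernel contained in $\pi_3(\Top/\mathrm O)\cong\Z/2$.
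\end{proof}

\section{Applications}

\subsection{The Gromoll filtration}
\begin{proof}[Proof of Corollary~\ref{cor:grom}]
Consider the commutative square of connecting homomorphisms
\[\begin{tikzcd}[row sep=0.45cm]
\pi_{4k}(\G(6)/\Top(6))\rar\dar&\pi_{4k-1}(\Top(6)/\mathrm O(6))\dar\\
\pi_{4k}(\G/\Top)\rar&\pi_{4k-1}(\Top/\mathrm O).
\end{tikzcd}\]
The lower right group is $\Theta_{4k-1}$, and the image of the bottom map is $bP_{4k}$. Morlet's equivalence $\BDiff_\partial(D^6)\simeq\Omega_0^6(\Top(6)/\mathrm O(6))$ \cite[Essay V]{KS} identifies the right vertical map with the map in the statement; see \cite[Section 2]{CS}. By Theorem~\ref{thm:main}, the cokernel of the left vertical map is a finite $2$-group. So the image of the right vertical map contains $2^a\cdot bP_{4k}$ for some $a$, and hence every element of $bP_{4k}$ of odd order.
\end{proof}

\subsection{Surgery for fibre bundles}
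Fix $j\ge6$ and an admissible manifold $M$ of dimension $d\ge9$. Write
\[\Lambda(M):=\pi_j\big(\Aut_\partial(M)/\widetilde{\Homeo}_\partial(M)\big)\otimes\Z_p,\]
and let $I(M)\le\Lambda(M)$ be the $\Z_p$-span of the image of \eqref{eq:forget}. The groups in question are finitely generated. So Theorem~\ref{thm:BL} follows once we show $I(M)=\Lambda(M)$ for every odd $p$.

By the surgery exact sequence, the normal invariant identifies $\Lambda(M)$ with the kernel of the surgery obstruction
\begin{equation}\label{eq:surgery}
[\Sigma^j(M/\partial M),\G/\Top]\otimes\Z_p\longrightarrow L_{d+j}(\Z)\otimes\Z_p.
\end{equation}
The top cell of $M$ splits this map, so restriction identifies the kernel with $[\Sigma^j(M_0/A),\G/\Top]\otimes\Z_p$. Here a quotient by the empty set adds a basepoint. We first prove the claim modulo torsion.

\begin{lem}\label{lem:modtorsion}
The module $\Lambda(M)$ is generated by $I(M)$ and torsion elements.
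\end{lem}

\begin{proof}
Taking stable vertical tangent bundles defines a map
\[\Lambda(M)\longrightarrow[\Sigma^j(M_0/A),\BSTop]\otimes\Z_p,\]
which up to sign is induced by the rational equivalence $\G/\Top\to\BSTop$. Its kernel is thus torsion. It suffices to show that each $x\in\Lambda(M)$ has the same image as an element of $I(M)$.

View $x$ as a pointed map $\Sigma^{j-6}(M_0/A)\to\Omega^6(\G/\Top)^\wedge$, whose target is connected. Composing with the map $s$ of Theorem~\ref{thm:section} and taking adjoints gives a map
\[\zeta\colon\Sigma^j(M_0/A)\longrightarrow\BSTop(6)^\wedge.\]
Its stabilisation is the bundle underlying $x$, and $t\zeta$ is nullhomotopic in $\hY_6$.

Next we make room for $\zeta$ in the tangent bundle. The pair $(M_0,\partial M_0)$ is $2$-connected, so $M_0$ has the homotopy type of a complex of dimension $\le d-3$. Let $2i+1$ be the largest odd number $\le d-6$. The space $\mathrm{SO}/\mathrm{SO}(2i+1)$ is $p$-locally $(4i+2)$-connected, and $4i+3\ge d-3$ since $d\ge9$. By obstruction theory, $TM_0$ is $p$-locally of the form $V\oplus\R^6$.

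The bundle $V\oplus\zeta$ over $S^j\times M_0$ defines an element of
\[\pi_j\big(\Map_A(M_0,\BSTop(d)^\wedge),TM_0\big)\cong\Pi\otimes\Z_p,\quad\text{where }\Pi:=\pi_j\big(\Map_A(M_0,\BSTop(d)),TM_0\big).\]
By Lemma~\ref{lem:operads}~\ref{op:iii}, the nullhomotopy of $t\zeta$ shows that this element vanishes in $\pi_j(\Map_A(M_0,\hY_d))$. By Lemma~\ref{lem:operads}~\ref{op:ii} and \ref{F1}, it then vanishes in $\pi_j(\Map_A(M_0,Y_d^m))\otimes\Z_p$ for every $m$. As $\Z_p$ is flat, it is a $\Z_p$-linear combination of elements of the kernel of $\Pi\to\pi_j(\Map_A(M_0,Y_d^m))$. For suitable $m$, Corollary~\ref{cor:change}~\ref{ch:ii} realises these by fibre bundles. The corresponding element of $I(M)$ has the same stable vertical tangent bundle as $\pm x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BL}]
Choose a smooth structure on $M$. By Smale's theorem, $M$ has a handle decomposition with one $0$-handle, some handles of indices between $3$ and $d-3$, and one $d$-handle if $M$ is closed. We prove $I(M)=\Lambda(M)$ by induction on the largest index $i$ of a handle. If $i=0$, then $M$ is a disc and $\Lambda(M)=0$.

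Otherwise let $M'\subset M$ be the union of the handles of index $<i$. It is $2$-connected, and so is its boundary: if $i=d$ the boundary is a sphere, and if $i\le d-3$ then $M'$ has only handles of index $\le d-4$. So $M'$ is admissible, and $I(M')=\Lambda(M')$ by induction. The cocores of the $i$-handles give a cofibre sequence $\bigvee S^{d-i}\to M/\partial M\to M'/\partial M'$. Collapsing onto $M'/\partial M'$ is compatible with the surgery obstruction \eqref{eq:surgery}, so we obtain an exact sequence
\[\Lambda(M')\longrightarrow\Lambda(M)\overset{\rho}{\longrightarrow}\bigoplus\pi_{j+d-i}(\G/\Top)\otimes\Z_p.\]
The first map extends a bundle by the trivial bundle on the complement of $M'$. It therefore sends $I(M')$ into $I(M)$, and it follows that $\ker\rho\subset I(M)$. The target of $\rho$ is torsion-free because $p$ is odd, so $\ker\rho$ contains all torsion elements of $\Lambda(M)$. By Lemma~\ref{lem:modtorsion} we conclude that $I(M)=\Lambda(M)$.
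\end{proof}

\end{document}
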